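\documentclass[reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ep}{\epsilon}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
\textbf{Many-body localization in almost periodic spin chains\\ by Renormalization Group}

\vspace{0.8cm}

{\footnotesize ABSTRACT

\vspace{0.3cm}

\parbox[c]{300pt}{We prove many-body localization, at all energies and uniformly in the length, for spin chains in quasiperiodic and limit periodic fields whose hull is a typical sum of step functions. The interaction is weak, short ranged and translation invariant, otherwise arbitrary, and may be periodic in time. The proof is a Picard iteration of a quadratic renormalization group equation in an $\ell^s$ space with $s<1$.}}
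\end{center}

\section{Introduction}

A chain of spins $\frac12$ with the Hamiltonian
\begin{equation}\label{int}
H_0=\sum_x\,(h_xZ_x+JZ_xZ_{x+1})
\end{equation}
is integrable: all the Pauli matrices $Z_x$ are conserved. A local perturbation of $H_0$ is called many-body localized if it is diagonalized by a unitary that maps local operators to exponentially localized ones, with bounds independent of the length of the chain \cite{spa,hno}. The deformed $Z_x$ are then a complete set of local integrals of motion, and the chain does not thermalize. Localization was predicted for random fields in \cite{baa,gmp} and for quasiperiodic ones in \cite{iorh}; the latter are used in the experiment \cite{sch}. It is expected to survive periodic driving \cite{adh}, and the discrete time crystals of \cite{klms,ebn} rest on this expectation.

Mathematical results for interacting chains are less complete. For independent random fields Imbrie \cite{imb} derived localization from an assumption on level spacings. Without that assumption De Roeck, Giacomin, Huveneers and Pro\'sniak \cite{dghp} proved it for a chain of length $L$ and coupling $\lambda$ with probability at least $e^{-\lambda^cL}$, a bound which vanishes as $L\to\infty$. The recent survey \cite{huv} discusses the passage to probability close to one as an open problem. Elgart and Klein \cite{ek} treat the random XXZ chain in fixed energy intervals. For quasiperiodic fields Mastropietro \cite{mas} proved localization in the ground state. We know of no result covering all energies for a non-solvable chain in an almost periodic field.

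The problem is one of small denominators. For the KAM theorem, De Simone and Kupiainen \cite{dk}, building on \cite{bgk}, replaced the Newton iteration by a renormalization group (RG) flow. The denominators are cut off according to their size, and those not yet resolved are kept in a renormalized problem. That problem obeys an evolution equation with quadratic nonlinearity, the Polchinski equation \cite{pol}, which is solved by Picard iteration in norms with a slowly decreasing exponential weight.

In this paper we write each step of a KAM iteration for spin chains as a quadratic flow, solved by Picard iteration as in \cite{dk}, and prove localization for fields $h_x=F(T^x\theta)$, where $T$ is for instance a Diophantine rotation or the dyadic adding machine. The hull $F$ is a series of step functions with random coefficients, whose law does not involve the perturbation. With probability at least $1-\lambda^c$ the chain is localized for all $\theta$ and all lengths at once. No assumption on level spacings is made. Periodic driving is allowed, and as a consequence we obtain time crystals of infinite lifetime. Such hulls were used for Schr\"odinger operators by Chulaevsky \cite{chu}, and the theorem is a many-body counterpart of the examples of Craig \cite{cra} and P\"oschel \cite{pos}. It does not cover independent fields, or continuous hulls on the circle such as the cosine.

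Two further things differ from the scheme of \cite{dk}.

First, there is no Ward identity that cancels the diagonal terms. They are absorbed in the denominators, which then depend on distant spins. The RG equation becomes a flow of unitary conjugations, of the kind introduced by Wegner \cite{weg} and by G\l azek and Wilson \cite{gw}.

Secondly, we cannot use a Diophantine condition on the denominators. There are $4^L$ transitions on $L$ sites, and a lower bound for all of them costs a fixed amount of exponential decay each time $L$ is doubled. In \cite{imb,dghp} this is overcome by probabilistic estimates of products of denominators. We instead measure the perturbation by the sum of the $s$-th powers of its matrix elements, as suggested by the fractional moments of \cite{am,imb}, and maximize each element over the fine part of the field. The coarse part determines this sum, and the fine part decides which of its terms stay unresolved at the next scale. So their expected share is small, whereas a denominator costs only its $s$-th power.

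\section{The RG Equation}

Intervals will be finite nonempty intervals of $\Z$, and $|I|$ is the number of sites. We treat together the \emph{field case} $O_x=Z_x$ and the \emph{bond case} $O_x=Z_xZ_{x+1}$. On an interval $\Lambda$ let
\begin{equation}\label{ham}
H^\Lambda(\phi)=H_0^\Lambda+\sum_{I\subset\Lambda}\lambda^{|I|}W_I(\phi),\qquad
H_0^\Lambda=\sum_x h_xO_x+J\sum_xZ_xZ_{x+1},
\end{equation}
where $J\in\R$ and only terms supported in $\Lambda$ are kept. The operator $W_I(\phi)$ is self-adjoint, acts on the interval $I$ and is $2\pi$-periodic and $C^k$ in $\phi$. We assume that $W_{I+x}$ is the translate of $W_I$ and that
\begin{equation}\label{W}
\|\partial_\phi^iW_I(\phi)\|\le1,\qquad 0\le i\le k .
\end{equation}
Up to a change of the parameter $\lambda$ this includes all translation invariant perturbations of finite range, such as the Heisenberg interaction or a transverse field. In the bond case we ask that $W_I$ commute with $Z_{\min I}$. This is only a boundary condition: it is achieved by adding a site to the left of each $I$ and replacing $\lambda$ by $\sqrt\lambda$.

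Fix $\omega>0$. Let $S^\Lambda(\tau)$ be the propagator of $H^\Lambda(\omega\tau)$ from time $0$ to time $\tau$, and put $\cE_\tau(B)=S^\Lambda(\tau)^*BS^\Lambda(\tau)$. The chain is \emph{static} if $W$ does not depend on $\phi$.

The role of Fourier modes is played by the \emph{terms} $q=(I,\sigma,\sigma',m)$, where $I=I_q$ is an interval, $\sigma,\sigma'\in\{\pm1\}^I$ and $m\in\Z$. We set
$$
e_q=e^{im\phi}\,|\sigma\rangle\langle\sigma'| ,
$$
acting as the identity outside $I$. A term is \emph{neutral} if $\sigma=\sigma'$ and $m=0$. An \emph{interaction} $B$ is a family of numbers $B_q$, absolutely summable for each fixed $I_q$, and we write
$$
B_I=\sum_{I_q=I}B_qe_q,\qquad B^\Lambda=\sum_{I\subset\Lambda}B_I .
$$
The operators $B^\Lambda$ determine $B$, by induction on $|\Lambda|$. If $I_q$ meets $I_{q'}$, then $e_qe_{q'}$ is either zero or equal to $e_{q''}$ for a single term with $I_{q''}=I_q\cup I_{q'}$. Summing over such pairs defines an interaction $[A,B]$ with $[A,B]^\Lambda=[A^\Lambda,B^\Lambda]$.

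Write the Hamiltonian as $D+V$, where $D$ has only neutral terms. Then $D^I$ is a function of the spins in $I$, and the denominator of $q$ is
\begin{equation}\label{den}
\Delta_q=m\omega+D^I(\sigma)-D^I(\sigma').
\end{equation}
If $K\supset I$ is an interval and $\rho\in\{\pm1\}^{K\setminus I}$, the term $q\rho=(K,\sigma\rho,\sigma'\rho,m)$ is called an \emph{extension} of $q$; we allow $K=I$. Given a cutoff $\eta\ge1$, let $\cN$ be a set of terms such that
\begin{equation}\label{cut}
|\Delta_{q\rho}|\ge\eta^{-1}\quad\text{for all }q\in\cN\text{ and all extensions }q\rho .
\end{equation}
Let $\chi V$ be the part of $V$ with terms in $\cN$, and define
\begin{equation}\label{gamma}
(\gamma V)^\Lambda=\sum_{q\in\cN,\ I_q\subset\Lambda}V_q\sum_{\rho\in\{\pm1\}^{\Lambda\setminus I_q}}\Delta_{q\rho}^{-1}\,e_{q\rho}.
\end{equation}
We check in Section 3 that $\gamma V$ is an interaction. Since $\sum_\rho e_{q\rho}=e_q$,
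\begin{equation}\label{hom}
[-i\omega\partial_\phi+D^\Lambda,(\gamma V)^\Lambda]=(\chi V)^\Lambda .
\end{equation}
The RG equations are
\begin{align}
\dot V&=-\chi V+[\gamma V,V],\label{RG}\\
\dot U^\Lambda&=(\gamma V)^\Lambda U^\Lambda,\qquad U^\Lambda|_{t=0}=1,\label{Ueq}
\end{align}
where the dot is the derivative in the RG time $t$. By \eqref{hom}, $(\gamma V)^\Lambda$ and hence $U^\Lambda$ are $C^1$ in $\phi$, and
\begin{equation}\label{conj}
(U^\Lambda)^{-1}\big(-i\omega\partial_\phi+D^\Lambda+V^\Lambda(t)\big)U^\Lambda\quad\text{is independent of }t .
\end{equation}
We will run the flow for a finite time, move the neutral part of $V$ into $D$, increase $\eta$, and continue.

It remains to describe the fields. Let $T$ be a bijection of a set $\Theta$. Let $\cP_0=\{\Theta\},\cP_1,\dots$ be finite partitions of $\Theta$, each refining the preceding one, and let $P_n(\theta)$ be the cell of $\cP_n$ containing $\theta$. The \emph{$n$-pattern} of $\theta$ on an interval $K$ is the sequence $(P_n(T^x\theta))_{x\in K}$. We assume:
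\begin{itemize}
\item[(a)] For all large $n$, $P_n(T^x\theta)\ne P_n(\theta)$ whenever $\theta\in\Theta$ and $0<|x|\le n^2$.
\item[(b)] There are $C_0$ and $d\ge1$ such that, for $n\le n'$ and $L\ge1$, the points of a cell of $\cP_n$ have at most $C_0(2^{n'-n}L)^d$ different $n'$-patterns on $[-L,L]$.
\end{itemize}
For the quasiperiodic example take $\Theta=\R/\Z$, $T\theta=\theta+\alpha$ with $\alpha$ Diophantine, and the half-open dyadic arcs of length $2^{-n}$. Then (a) is clear. Also (b) holds with $d=1$, because each of $2L+1$ translates of $\cP_{n'}$ cuts an arc of $\cP_n$ in at most $2^{n'-n}$ points. Diophantine translations of the $d$-torus with dyadic cubes are treated coordinatewise. For the limit periodic example take the $2$-adic integers, $T\theta=\theta+1$, and the residue classes modulo $2^n$; again $d=1$.

Fix $\nu>d$, an integer $n_*\ge0$ and a real function $F_*$ constant on the cells of $\cP_{n_*}$. With independent variables $\xi_{n,P}$ uniformly distributed on $[-1,1]$, put
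\begin{equation}\label{hull}
h_x=F(T^x\theta),\qquad F(\theta)=F_*(\theta)+\sum_{n>n_*}a_n\,\xi_{n,P_n(\theta)},\qquad a_n=2^{-\nu n}.
\end{equation}
On the circle $F$ has bounded variation, and by the choice of $F_*$ and $n_*$ it can be made uniformly close to any given continuous function. All constants below may depend on the data in (a), (b) and on $\nu,n_*,F_*,J,\omega$, but not on $W,\lambda,\xi,\theta,\Lambda$.

\begin{theorem}\label{main}
There are $k$, $c>0$ and $\lambda_0>0$ such that for every $W$ as above and $0<\lambda<\lambda_0$ the following holds with probability at least $1-\lambda^c$. For every $\theta\in\Theta$ there is a real neutral interaction $G$, with $\|G_I\|\le\lambda^ce^{-|I|}$, such that on every interval $\Lambda$
\begin{equation}\label{diag}
S^\Lambda(\tau)=U^\Lambda(\omega\tau)^*\,e^{-i\tau(H_0^\Lambda+G^\Lambda)}\,U^\Lambda(0).
\end{equation}
Here $U^\Lambda(\phi)$ is unitary, continuous and $2\pi$-periodic in $\phi$, and constant in the static case. If $B$ acts on the site $x$ and $\|B\|\le1$, then $U^\Lambda B(U^\Lambda)^*$ and $(U^\Lambda)^*BU^\Lambda$ are both of the form
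\begin{equation}\label{loc}
B+\sum_{I:\ x\in I\subset\Lambda}R_I(\phi),\qquad \|R_I(\phi)\|\le\lambda^ce^{-|I|},
\end{equation}
where $R_I$ acts on $I$ and does not depend on $\Lambda$.
\end{theorem}

In the static case the operators $(U^\Lambda)^*Z_xU^\Lambda$ are the local integrals of motion. The consequences for the dynamics are as follows.

\begin{theorem}\label{dyn}
On the event of Theorem \ref{main}, for all $\theta$, $\Lambda$ and $\tau$:
\begin{itemize}
\item[(i)] $\|\cE_\tau(Z_x)-Z_x\|\le C\lambda^c$ for all $x\in\Lambda$.
\item[(ii)] $\|[\cE_\tau(B),B']\|\le C(1+|\tau|)e^{-|x-y|/6}$ if $B,B'$ have norm one and act on the sites $x,y$.
\item[(iii)] In the static case $\|\cE_\tau(H^{\Lambda'})-H^{\Lambda'}\|\le C\lambda^c$ for all intervals $\Lambda'\subset\Lambda$.
\end{itemize}
Moreover, in the bond case let $W$ be $\pi$-periodic and vanish near $\phi=0$, and let all spins be flipped at the times $N\pi/\omega$, $N\ge1$. Then with probability at least $1-\lambda^c$ the operator $Z_x$ evolved through $N$ flips is within $C\lambda^c$ of $(-1)^NZ_x$, for all $N,x,\theta,\Lambda$.
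\end{theorem}

The jumps of $F$ cannot be avoided in a statement as uniform as (i). If $F$ is continuous on the circle, then $F(\theta)=F(\theta+\alpha)$ for some $\theta$, and the Heisenberg interaction on $\Lambda=\{0,1\}$ then exchanges two opposite spins however small $\lambda$ is.

\section{Identities}

We collect the algebraic properties of the flow that the estimates rely on.

\subsection{Restriction to intervals}

Let $q\in\cN$, and let $\rho$ consist of $l$ spins $\rho_-$ to the left of $I_q$ and $r$ spins $\rho_+$ to the right. For $0\le l'\le l$ and $0\le r'\le r$ denote by $\Delta_{l',r'}$ the denominator of the extension by the $l'$ and $r'$ spins of $\rho$ nearest to $I_q$. Put
\begin{equation}\label{g}
g_{q,\rho}=\Delta_{l,r}^{-1}-\Delta_{l-1,r}^{-1}-\Delta_{l,r-1}^{-1}+\Delta_{l-1,r-1}^{-1},
\end{equation}
where summands with an index $-1$ are omitted. The sum of these differences over $l'\le l$, $r'\le r$ telescopes to $\Delta_{l,r}^{-1}$. Hence \eqref{gamma} comes from the interaction
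\begin{equation}\label{gamma2}
\gamma V=\sum_{q\in\cN}\sum_\rho V_q\,g_{q,\rho}\,e_{q\rho}.
\end{equation}
It follows that the right side of \eqref{RG} on an interval $K$ involves only the terms of $V$, $D$ and $\cN$ contained in $K$. So \eqref{RG} restricts to a quadratic differential equation in the $\ell^1$ space of terms contained in $K$, and its solutions are unique.

In the bond case the terms of \eqref{ham} satisfy $\sigma_{\min I}=\sigma'_{\min I}$. This is preserved by products and extensions, so only such terms occur in $V$, and we admit only those in $\cN$. In both cases, therefore,
\begin{equation}\label{flip}
\sigma\ne\sigma'\ \Longrightarrow\ |O_y(\sigma)-O_y(\sigma')|=2\ \text{ for some $O_y$ supported in $I$}.
\end{equation}
In the static case only $m=0$ occurs.

\subsection{Reality}

Let $q^*=(I,\sigma',\sigma,-m)$. Then $e_{q^*}=e_q^*$ and $\Delta_{q^*\rho}=-\Delta_{q\rho}$. Our sets $\cN$ will be invariant under $q\mapsto q^*$. If $D$ is real this gives $(\gamma V)^*=-\gamma(V^*)$, so $V^*$ solves \eqref{RG} whenever $V$ does. By uniqueness a self-adjoint $V$ stays self-adjoint, and then $U^\Lambda$ is unitary.

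\subsection{$\Z$ action}

For $n\ge n_*$ let $F_n$ be the series \eqref{hull} stopped at level $n$, and let $\cF_n$ be the $\sigma$-algebra generated by the $\xi$ of levels up to $n$. We regard the field as a complex parameter in
$$
\cB_n(\theta)=\{h\in\C^\Z:\ |h_x-F_n(T^x\theta)|<3a_n\text{ for all }x\}.
$$
Since $\sum_{i>n}a_i\le a_n$, the true field \eqref{hull} lies in every $\cB_n(\theta)$, and
\begin{equation}\label{nest}
h\in\cB_{n'}(\theta),\ n'\ge n+2\ \Longrightarrow\ |h_x-F_n(T^x\theta)|\le2a_n .
\end{equation}
We say that an interaction $B_q(\theta,h)$, $h\in\cB_n(\theta)$, is \emph{of type} $(n,w)$ if it is $\cF_n$-measurable and
\begin{itemize}
\item $B_q$ depends on $h$ analytically, and only through $h|_{I_q}$;
\item $B_q$ depends on $\theta$ only through its $n$-pattern on $I_q+[-w,w]$;
\item $B_{q+x}(\theta,h)=B_q(T^x\theta,h_{\cdot+x})$ for all $x\in\Z$.
\end{itemize}
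Suppose that $D$ and $V(0)$ are of type $(n,w)$, and let $n'\ge n+2$. Suppose that $q\in\cN$ is decided by a translation invariant measurable rule from the denominators of the extensions within $I_q+[-\ell,\ell]$, evaluated at the centre of $\cB_{n'}(\theta)$, and that \eqref{cut} holds throughout $\cB_{n'}(\theta)$. Then $\cN$ does not depend on $h$, and by Section 3.1 all Picard iterates of \eqref{RG} are of type $(n',w+\ell)$.

\section{Estimates}

We fix the exponents
\begin{equation}\label{exp}
b=\frac{\nu-d}2,\qquad\kappa=\frac b{2\nu}<\frac14,\qquad s=\frac{b\kappa}{16\nu}.
\end{equation}
For $B$ of type $(n,w)$ and $1\le\beta\le2$ let
\begin{gather}
N_{n,\beta}(B,\theta)=\sum_{q:\ 0\in I_q}e^{\beta|I_q|}\sup_{h\in\cB_n(\theta)}|B_q(\theta,h)|^s,\label{N}\\
|B|_{n,\beta}=\sup_\theta N_{n,\beta}(B,\theta),\qquad
\|B\|_{n,\beta}=\sum_{P\in\cP_n}\sup_{\theta\in P}N_{n,\beta}(B,\theta).\label{norms}
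\end{gather}
Replacing $0\in I_q$ by $y\in I_q$ in \eqref{N} gives $N_{n,\beta}(B,T^y\theta)$. These quantities obey the triangle inequality because $(\sum z_i)^s\le\sum z_i^s$, which we use throughout. They are measurable in $\xi$, since a finite part of \eqref{N} involves finitely many patterns. From (b) we have, for $n'\ge n+2$ and $y\in\Z$,
\begin{gather}
|B|_{n',\beta}\le\|B\|_{n,\beta},\qquad\|B\|_{n',\beta}\le C_02^{d(n'-n)}\|B\|_{n,\beta},\label{refine}\\
\sum_{P\in\cP_n}\sup_{\theta\in P}N_{n,\beta}(B,T^y\theta)\le C_0(1+|y|)^d\|B\|_{n,\beta}.\label{shift}
\end{gather}
The last bound holds because the image of a cell under $T^{-y}$ meets at most $C_0(1+|y|)^d$ cells.

We begin with the linear equation obtained from \eqref{RG} by regarding $\gamma V$ as known. In the next two propositions the coefficients may depend on parameters, and absolute values then stand for suprema over the parameters, taken term by term.

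\begin{proposition}\label{linear}
Let $0<\delta\le1\le\beta$, let $\chi$ be the projection on any set of terms, and let $A(t)$ be an interaction, piecewise continuous on $[0,t_1]$. Suppose that $\bar A_q=\int_0^{t_1}|A_q(t)|\,dt$ satisfies
\begin{equation}\label{z}
\sup_y\sum_{q:\ y\in I_q}e^{\beta|I_q|}\bar A_q^{\,s}\le z\le\delta/8 .
\end{equation}
Let $B$ solve $\dot B=-\chi B+[A,B]$ and put $R=B(t_1)-e^{-t_1\chi}B(0)$. Then for every interval $K$
\begin{equation}\label{R}
e^{(\beta-3\delta)|K|}\sum_{I_q=K}|R_q|^s\le\frac{8z}\delta\,e^{-\delta|K|}\sum_{I_q\subset K}e^{\beta|I_q|}|B_q(0)|^s .
\end{equation}
\end{proposition}

\begin{proof}
Expand $B(t_1)$ in powers of $A$; the series converges in the $\ell^1$ space of terms in $K$. A contribution to $R_K$ is labelled by a term $q_0$ of $B(0)$ and a word of $p\ge1$ letters. A letter is a term $q_i$ together with the side from which $e_{q_i}$ multiplies. Writing $I_i=I_{q_i}$, we have $K=I_0\cup\dots\cup I_p$. The operator $e^{-t\chi}$ multiplies each term by a number in $(0,1]$. So the contribution is a multiple of a single $e_q$, with a coefficient bounded by
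$$
|B_{q_0}(0)|\int_{0<u_1<\dots<u_p<t_1}\prod_{i=1}^p|A_{q_i}(u_i)|\,du .
$$
Following Cartier and Foata \cite{cf}, call two words equivalent if they are related by exchanges of adjacent letters with disjoint intervals. Equivalent words produce the same $e_q$. They are permutations of each other, so the contributions of a whole class add up to at most $|B_{q_0}(0)|\prod_i\bar A_{q_i}$. We take the $s$-th power only after this summation.

To count the classes, exchange two adjacent letters whenever the interval of the second lies entirely to the left of that of the first. This lowers the number of inversions in the sequence $(\min I_i)_{i\ge1}$, so the procedure stops. Thus each class contains a word for which the numbers
$$
k_1=\max I_1-\min K,\qquad k_i=\max I_i-\min I_{i-1}\quad(2\le i\le p)
$$
are nonnegative. We have $\sum k_i\le|K|+\sum_{i\ge1}|I_i|$ and $|K|\le\sum_{i\ge0}|I_i|$, and therefore
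$$
e^{(\beta-3\delta)|K|}\le e^{-\delta|K|}\,e^{\beta|I_0|}\prod_{i=1}^pe^{\beta|I_i|-\delta k_i}.
$$
Given the preceding letters, $k_i$ fixes the site $\max I_i$. Summing over the letters from the last to the first, each gives a factor at most $2z\sum_{i\ge0}e^{-\delta i}\le4z/\delta\le\frac12$. The sum over $p\ge1$ yields \eqref{R}.
\end{proof}

The next bound shows that the dependence of the denominators on distant spins costs only a power of $\eta$. It uses that an interval can grow in only two directions.

\begin{proposition}\label{prop}
Suppose that $|D|_{n,\beta}\le M$ with $M\ge1$, and that \eqref{cut} holds on every $\cB_n(\theta)$, with a set $\cN$ that is covariant under the $\Z$ action. Then for $0<\delta\le1$
\begin{equation}\label{gammabound}
|\gamma V|_{n,\beta-\delta}\le CM^2\delta^{-1}\eta^{3s}\,|\chi V|_{n,\beta}.
\end{equation}
\end{proposition}

\begin{proof}
Fix $q\in\cN$ and an extension $q\rho$ with interval $K$, in the notation of \eqref{g}. Only terms of $D$ that meet $I_q$ contribute to the denominators. For $l\ge1$ let $u_-(\rho_-)$ be the sum of $|D_{q'}|$ over the neutral $q'$ that meet $I_q$, have left end $\min K$ and agree with $\rho_-$. Define $u_+(\rho_+)$ symmetrically. For $l,r\ge1$ let $u(\rho)$ be the sum over the $q'$ with $I_{q'}=K$ that agree with $\rho$. Then for $l'\le l$, $r'\le r$
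\begin{gather*}
|\Delta_{l,r'}-\Delta_{l-1,r'}|\le u_-,\qquad|\Delta_{l',r}-\Delta_{l',r-1}|\le u_+,\\
|\Delta_{l,r}-\Delta_{l-1,r}-\Delta_{l,r-1}+\Delta_{l-1,r-1}|\le u .
\end{gather*}
For $l,r\ge1$ write
$$
g_{q,\rho}=\frac{\Delta_{l-1,r}-\Delta_{l-1,r-1}}{\Delta_{l-1,r}\Delta_{l-1,r-1}}-\frac{\Delta_{l,r}-\Delta_{l,r-1}}{\Delta_{l,r}\Delta_{l,r-1}} .
$$
The numerators differ by at most $u$, and the reciprocals of the denominators by at most $2\eta^3u_-$. Hence $|g_{q,\rho}|\le2\eta^3u_-u_++\eta^2u$. If only one of $l,r$ is nonzero we have $|g_{q,\rho}|\le\eta^2u_-$ or $\eta^2u_+$, and if both vanish $|g_{q,\rho}|\le\eta$.

A term $q'$ occurring in $u_-(\rho_-)$ contains the site $\min I_q$ and determines $l$ and $\rho_-$. Thus $\sum_{l,\rho_-}e^{\beta l}u_-^s\le M$. In the same way $\sum e^{\beta r}u_+^s\le M$ and $\sum e^{\beta(l+r)}u^s\le M$, so that
$$
\sum_\rho e^{\beta(l+r)}|g_{q,\rho}|^s\le CM^2\eta^{3s}.
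$$
If $0\in K$ then $|K|\ge|\min I_q|$. Therefore \eqref{gamma2} gives
$$
N_{n,\beta-\delta}(\gamma V,\theta)\le CM^2\eta^{3s}\sum_ye^{-\delta|y|}N_{n,\beta}(\chi V,T^y\theta),
$$
which implies \eqref{gammabound}.
\end{proof}

We now choose the scales. Let
\begin{equation}\label{scales}
\begin{gathered}
n_0=\lfloor s\nu^{-1}\log_2\lambda^{-1}\rfloor,\qquad n_{j+1}=\lceil(1+\kappa)n_j\rceil,\qquad\ep_j=2^{-bn_j},\\
\delta_j=n_j^{-1/4},\quad\beta_j=2-4\sum_{i<j}\delta_i,\quad\ell_j=\lceil4s\nu n_j\rceil,\quad w_j=\sum_{i<j}\ell_i .
\end{gathered}
\end{equation}
We take $\lambda$ small, that is $n_0$ large, without further mention. Then $n_0\ge n_*$, $n_j+2\le n_{j+1}\le2n_j$, $\beta_j\ge\frac32$ and $w_{j+1}\le Cn_j$.

Let $D_0$ be the neutral part of \eqref{ham} and $V_0$ the rest. The inductive hypothesis is:
\begin{itemize}
\item[(I$_j$)] $D_j=D_0+G_1+\dots+G_j$, where $G_i$ is neutral, of type $(n_i,w_i)$, and $\|G_i\|_{n_i,\beta_i}\le\ep_i$. The interaction $V_j$ has no neutral terms, is of type $(n_j,w_j)$, and $\|V_j\|_{n_j,\beta_j}\le\ep_j$. All of these are self-adjoint for real $h$.
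\end{itemize}
Take $k=\lceil2/s\rceil$ in \eqref{W}. The coefficients of the perturbation are then at most $\lambda^{|I|}\max(1,|m|)^{-2/s}$, so its sum \eqref{N} with $\beta=2$ is at most
\begin{equation}\label{init}
C\sum_{l\ge1}l\,(4e^2\lambda^s)^l\le C\lambda^s\le C2^{-\nu n_0}.
\end{equation}
As $\cP_{n_0}$ has at most $C_02^{dn_0}$ cells and $\nu-d=2b$, (I$_0$) holds. Note also that (I$_j$) implies $|D_j|_{n_j,\beta_j}\le C$.

Assume (I$_j$). We drop the index $j$, mark $j+1$ by a prime, and set
\begin{equation}\label{eta}
L=n^{3/2},\qquad\eta^{-1}=n^3a_{n'} .
\end{equation}
By \eqref{exp}, $\eta^{3s}\le2^{6s\nu n}\le\ep^{-1/8}$. A term is \emph{short} if $|I_q|\le L$. A short non-neutral term $q$ is \emph{resonant} at $\theta$ if some extension within $I_q+[-\ell,\ell]$ has $|\Delta_{q\rho}|<2\eta^{-1}$ at the centre $h_x=F_{n'}(T^x\theta)$ of $\cB_{n'}(\theta)$. The remaining short non-neutral terms form $\cN$.

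\begin{proposition}\label{step}
The equation \eqref{RG} with $D=D_j$ and $V(0)=V_j$ has a solution of type $(n',w')$ for $0\le t\le n^2$. For every $\theta$ the generator $A=\gamma V$ satisfies \eqref{z} on $\cB_{n'}(\theta)$, with weight $\beta-\delta$ and $z=\ep^{3/4}$. Conditionally on $\cF_n$, with probability at least $1-\ep^{\kappa/4}$,
\begin{equation}\label{goal}
\|V(n^2)\|_{n',\beta'}\le\ep' .
\end{equation}
\end{proposition}

\begin{proof}
We treat in turn the denominators, the nonlinear term and the resonant terms.

\medskip\noindent\emph{Denominators.} Only the terms of $G_i$ that contain $y$ depend on $h_y$, and the sum of their moduli is at most $\ep_i^{1/s}\le a_{n_i}^2$. By \eqref{nest} and the Cauchy estimate, $G_i$ contributes at most $2a_{n_i}$ to $|\partial\Delta_q/\partial h_y|$ on $\cB_{n'}(\theta)$. Hence, for any term $q$ and any values of the $\xi$ of levels above $n$,
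\begin{equation}\label{der}
\Big|\frac{\partial\Delta_q}{\partial h_y}-O_y(\sigma)+O_y(\sigma')\Big|\le1\quad\text{on }\cB_{n'}(\theta),
\end{equation}
where $O_y$ is omitted unless it is supported in $I_q$.

Let $q\in\cN$. The interval $I_q+[-\ell,\ell]$ has at most $n^2$ sites. By \eqref{der} the denominators of the extensions inside it differ on $\cB_{n'}(\theta)$ from their central values by at most $9n^2a_{n'}$. Extending further adds only terms of $D$ that meet $I_q$ and have more than $\ell$ sites. These contribute at most
$$
L(Ce^{-\ell})^{1/s}\le CLe^{-4\nu n}\le a_{n'} .
$$
Since $10n^2a_{n'}\le\eta^{-1}$, \eqref{cut} holds on $\cB_{n'}(\theta)$.

\medskip\noindent\emph{The nonlinear term.} By Section 3.1 the short part $V^<$ of $V$ obeys the closed equation
\begin{gather*}
V^<(t)=e^{-t\chi}V^<(0)+\Phi(V^<,V^<)(t),\\
\Phi(B,B')(t)=\int_0^te^{-(t-u)\chi}[\gamma B(u),B'(u)]^<\,du .
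\end{gather*}
We solve it in the complete metric space of short interactions of type $(n',w')$, continuous in $t$. The metric $|\cdot|$ is $|\cdot|_{n',\beta}$ with the supremum over $t\in[0,n^2]$ added to that over $h$ in \eqref{N}.

For short $B,B'$ we have $|[B,B']|\le4L|B||B'|$. Indeed, there are two products, the origin lies in one of the two intervals, and the other interval contains one of its at most $L$ sites. Proposition \ref{prop} with $1/L$ in place of $\delta$ gives $|(\gamma B)^<|\le CL\eta^{3s}|B|$. Thus
$$
|\Phi(B,B')|\le n^C\ep^{-1/8}|B||B'| .
$$
By \eqref{refine}, $|e^{-t\chi}V^<(0)|\le\ep$. Since $n^C\ep^{7/8}$ is small, the Picard iteration is a contraction of the ball $|V^<|\le2\ep$.

The generator $A=\gamma V^<$ is now known. By Proposition \ref{prop} it satisfies \eqref{z} with weight $\beta-\delta$, the left side being at most $n^C\ep^{7/8}\le\ep^{3/4}$. Let $V$ solve the linear equation $\dot V=-\chi V+[A,V]$ with $V(0)=V_j$. Its short part is $V^<$ by uniqueness, so $A=\gamma V$ and $V$ solves \eqref{RG}. Its expansion in powers of $A$ shows that it is of type $(n',w')$.

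Put $R=V(n^2)-e^{-n^2\chi}V_j$. Proposition \ref{linear} gives
$$
N_{n',\beta'}(R,\theta)\le\frac{8\ep^{3/4}}\delta\sum_{K\ni0}e^{-\delta|K|}\sum_{y\in K}N_{n',\beta}(V_j,T^y\theta).
$$
From \eqref{refine} and $(d+b)\kappa\le\nu\kappa=b/2$ we have
\begin{equation}\label{lift}
\|V_j\|_{n',\beta}\le C_02^{(d+b)(n'-n)}\ep'\le C\ep^{-1/2}\ep' .
\end{equation}
Summing over the cells of $\cP_{n'}$ with the help of \eqref{shift}, we get
\begin{equation}\label{Rok}
\|R\|_{n',\beta'}\le n^C\ep^{1/4}\ep'\le\ep'/4 .
\end{equation}

\medskip\noindent\emph{Resonant terms.} It remains to bound $e^{-n^2\chi}V_j$ in the same norm. Its terms in $\cN$ gain the factor $e^{-sn^2}$, and those that are not short gain $e^{-4\delta L}=e^{-4n^{5/4}}$ from the change of weight. By \eqref{lift} these two parts together contribute at most $\ep'/4$. The resonant part contributes at most
$$
Y=\sum_{P\in\cP_{n'}}\sup_{\theta\in P}Y(\theta),\qquad
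Y(\theta)=\sum_{\substack{q\text{ resonant at }\theta\\0\in I_q}}e^{\beta|I_q|}\sup_{h\in\cB_n(\theta)}|(V_j)_q(\theta,h)|^s .
$$
We have returned here to the larger domain $\cB_n(\theta)$, so that the summands are $\cF_n$-measurable. Only the range of summation depends on the later $\xi$.

Fix $\theta$ and a short non-neutral $q$. If $\sigma=\sigma'$, all its denominators equal $m\omega$ with $m\ne0$, and $q$ is not resonant. Otherwise choose $y$ as in \eqref{flip}, and fix all the variables $\xi$ except $\xi_{n+1,P}$ with $P=P_{n+1}(T^y\theta)$. This variable does not enter the function $h\mapsto D_j(\theta,h)$. By (a), among the central fields on $I_q+[-\ell,\ell]$ it enters only $h_y$. So by \eqref{der} each denominator tested for $q$ is a real monotone function of it, with slope at least $a_{n+1}$ in modulus. Fewer than $2^{2\ell+2}$ denominators are tested, and $8s\nu=b\kappa/2$. Hence
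\begin{equation}\label{prob}
\mathbb P(q\text{ is resonant at }\theta\mid\cF_n)\le2^{2\ell+2}\,\frac{2\eta^{-1}}{a_{n+1}}\le Cn^32^{b\kappa n/2}\,2^{-\nu(n'-n)} .
\end{equation}

Since $L+w'\le n^2$, the value $Y(\theta)$ is determined by the $n'$-pattern of $\theta$ on $[-n^2,n^2]$. Choose one $\theta$ for each such pattern, independently of $\xi$. Then $Y$ is at most the sum of $Y(\theta)$ over the chosen points, and by (b) a cell of $\cP_n$ contains at most $C_0n^{2d}2^{d(n'-n)}$ of them. With \eqref{prob} and $\nu-d=2b$ we obtain
$$
\mathbb E(Y\mid\cF_n)\le n^C2^{b\kappa n/2}\,2^{-2b(n'-n)}\ep\le n^C\ep^{\kappa/2}\ep' .
$$
By Markov's inequality $Y\le\ep'/2$ with conditional probability at least $1-\ep^{\kappa/4}$. Together with \eqref{Rok} this proves \eqref{goal}.
\end{proof}

\section{The solution}

We first prove Theorem \ref{main}. When \eqref{goal} holds, let $G_{j+1}$ be the neutral part of $V(n_j^2)$ and $V_{j+1}$ the rest. By Proposition \ref{step} and Section 3.2 they satisfy (I$_{j+1}$), and the event \eqref{goal} is $\cF_{n_{j+1}}$-measurable. So (I$_j$) holds for all $j$ outside an event of probability at most $\sum_j\ep_j^{\kappa/4}\le\lambda^c$. Here and below $c>0$ may be decreased finitely many times.

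Suppose that all (I$_j$) hold, fix $\theta$, and evaluate everything at the true field \eqref{hull}. Placing the time intervals of the successive scales one after another, we get an anti-self-adjoint generator $A(t)$ for $t\in[0,\infty)$ with
\begin{equation}\label{total}
\sup_y\sum_{q:\ y\in I_q}e^{\frac32|I_q|}\Big(\int_0^\infty|A_q(t)|\,dt\Big)^s\le\sum_j\ep_j^{3/4}\le\lambda^c .
\end{equation}
We pass to operator norms by
\begin{equation}\label{op}
\sup_\phi\|B_I(\phi)\|\le\Big(\sum_{I_q=I}|B_q|^s\Big)^{1/s}.
\end{equation}
In particular $\int_0^\infty\sup_\phi\|A^\Lambda\|\,dt<\infty$. Hence the solution of $\dot U^\Lambda=A^\Lambda U^\Lambda$ starting at $1$ converges as $t\to\infty$, uniformly in $\phi$, to a unitary $U^\Lambda(\phi)$. Likewise $V_j^\Lambda\to0$ and $D_j^\Lambda\to H_0^\Lambda+G^\Lambda$, where $G$ is the sum of the $G_j$ and of the neutral part of the original perturbation. The bound on $G_I$ follows from (I$_j$), \eqref{init} and \eqref{op}.

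Let $U_j^\Lambda(\phi)$ be the unitary reached after $j$ scales. By \eqref{conj}, the propagator of $D_j^\Lambda+V_j^\Lambda(\omega\tau)$ is $U_j^\Lambda(\omega\tau)S^\Lambda(\tau)U_j^\Lambda(0)^*$. Letting $j\to\infty$ gives \eqref{diag}.

For any interaction $B$, the operators $U_j^\Lambda B^\Lambda(U_j^\Lambda)^*$ are obtained by solving $\dot B=[A,B]$. The inverse conjugation is obtained from the generator $-A$ run backwards in time. Apply Proposition \ref{linear} with $\chi=0$, $\beta=\frac32$, $\delta=\frac16$ and the bound \eqref{total}, and let $j\to\infty$. The coefficients converge because the operators converge on every interval. So either conjugate of $B^\Lambda$ equals $B^\Lambda+R^\Lambda$, where
\begin{equation}\label{final}
\|R_K(\phi)\|\le\Big(C\lambda^ce^{-|K|}\sum_{I_q\subset K}e^{\frac32|I_q|}|B_q|^s\Big)^{1/s}.
\end{equation}
If $B$ acts on the site $x$ and $\|B\|\le1$, the sum is bounded by a constant and vanishes unless $x\in K$. Since $1/s\ge2$ this gives \eqref{loc}, and Theorem \ref{main} is proved.

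We turn to Theorem \ref{dyn} and write $D=H_0+G$. By \eqref{loc} the two conjugations by $U^\Lambda$ in \eqref{diag} each change $Z_x$ by at most $C\lambda^c$, and $Z_x$ commutes with $D^\Lambda$. This is (i).

For (ii) we may assume $r=|x-y|\ge12$. By \eqref{diag} the commutator has the same norm as $[e^{i\tau D^\Lambda}\tilde Be^{-i\tau D^\Lambda},\tilde B']$, where $\tilde B,\tilde B'$ are of the form \eqref{loc}. Dropping from these the intervals with more than $r/3$ sites makes an error $Ce^{-r/6}$. What remains is supported in two intervals at distance at least $r/3$. The $D_I$ that meet both intervals have total norm at most $Ce^{-r/6}$, and dropping them makes an error $C|\tau|e^{-r/6}$. After that the commutator vanishes, because all the $D_I$ commute.

For (iii) apply \eqref{final} to the interaction $B$ formed by the terms of $H$ contained in $\Lambda'$. The intervals $K\subset\Lambda'$ give
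$$
B^{\Lambda'}+R^{\Lambda'}=U^{\Lambda'}H^{\Lambda'}(U^{\Lambda'})^*=D^{\Lambda'}.
$$
Any other $K$ with $R_K\ne0$ contains an end point of $\Lambda'$, and the sum in \eqref{final} is at most $C|K|$. So $U^\Lambda H^{\Lambda'}(U^\Lambda)^*$ is within $C\lambda^c$ of $D^{\Lambda'}$, which commutes with $D^\Lambda$.

For the last assertion let $\Pi$ be the product of the Pauli matrices $X_x$, $x\in\Lambda$. It flips all spins, and in the bond case it commutes with $H_0^\Lambda$. Define $\tilde W_I=W_I$ for $0\le\phi\le\pi$ and $\tilde W_I=\Pi W_I\Pi$ for $\pi\le\phi\le2\pi$. Since $W$ vanishes near $\pi\Z$, $\tilde W$ satisfies our assumptions. The evolution through $N$ flips is $\Pi^N\tilde S^\Lambda(N\pi/\omega)$, where $\tilde S^\Lambda$ is the propagator for $\tilde W$. As $\Pi Z_x\Pi=-Z_x$, the claim follows from (i) for $\tilde W$.

Finally, the hull may be chosen before the coupling. For a given $W$ the construction is jointly measurable in $\lambda$ and $\xi$, and for large $i$ the expected proportion of $\lambda\in[2^{-i-1},2^{-i}]$ at which it fails is at most $2^{-ci}$. These proportions are therefore almost surely summable. So for almost every $F$ the chain is localized for a set of $\lambda>0$ of density one at the origin.

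\end{document}
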